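# Egalitarian Allocation of Indivisible Chores: Beyond 2 − 1/m on Unrelated Machines

Claude

*Autonomous unpublished manuscript*

## Abstract

When indivisible chores are divided among $m$ agents with additive costs, a greedy rule minimizes the total cost. Minimizing the *largest* cost is the classical problem of scheduling on unrelated machines. Its best known approximation ratio is $2-1/m$, a refinement from 2005 of the ratio $2$ of Lenstra, Shmoys and Tardos. We give deterministic algorithms with ratio $2-\Omega(m^{-\delta})$ in polynomial time, for every fixed $\delta>0$, and with ratio $2-\Omega(1/\log m)$ in quasi-polynomial time. Both allow arbitrary costs. The allocation is produced by an ascending-price auction, in which a linear program rations the right to place very costly chores.

## 1 Introduction

Suppose that $n$ indivisible chores must be divided among $m$ agents, and that chore $j$ costs agent $i$ an amount $p_{ij}$. The *utilitarian* goal is to minimize the sum of the agents' costs. The *egalitarian* goal is to minimize the largest cost. *Leximin* refines it by turning next to the second-largest cost, and so on. The utilitarian goal is easy even with weights $y_i$ on the agents: each chore goes to an agent minimizing $y_ip_{ij}$.

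**Computing an Egalitarian Allocation.** Hartman, Aumann, Hassidim and Segal-Halevi (2025) show that, for non-negative utilities, weighted utilitarian optimization suffices to compute a leximin *lottery*. They ask what can be done for chores, and what can be done when a single outcome is required.

For additive costs, these two questions meet in makespan minimization on unrelated machines, $R\|C_{\max}$, whose approximability is a central open problem in scheduling (Schuurman and Woeginger 1999). Lenstra, Shmoys and Tardos (1990) gave a $2$-approximation and proved that a ratio below $3/2$ is NP-hard to achieve. Shchepin and Vakhania (2005) obtained $2-1/m$. To our knowledge this is still the best general bound; see Schieber, Shachnai and Tamir (2026) for a recent account.

**Contributions.** Let $|I|$ be the input length. We give deterministic algorithms for $R\|C_{\max}$ with the following guarantees (Theorem 8.1).

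| Approximation ratio | Running time |
|---|---|
| $2-\Omega\big(1/(m^{1/k}\log^4 m)\big)$, for any integer $k\ge1$ | $\lvert I\rvert^{O(k)}$ |
| $2-\Omega(1/\log m)$ | $\lvert I\rvert^{O(\log m)}$ |

The hidden constants are small, so the improvement is asymptotic in $m$. We do not obtain a constant ratio below $2$.

The allocation comes from an auction. Chores go where their price-weighted cost is least, and overloaded agents raise their prices. The difficulty is that a huge chore can drive an agent's price up and then leave that agent slightly underloaded. If this happens to many agents, prices can grow without bound on a feasible instance.

We therefore require *permits* for huge chores. Each permit is backed by a flow that shows how the agent could shed her other chores, and this flow may request further permits. The flows are never carried out. They determine which permits are issued, and they certify that prices stay bounded.

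**Organization.** Sections 2 and 3 fix tools and notation. Sections 4–6 form a chain of reductions, each ending with the procedure that the next section supplies: a round-or-cut oracle, a rounding procedure, and a permit issuer. Section 7 builds the issuer, and Section 8 assembles the theorem. Sections 9 and 10 give applications and open problems. One proof is deferred to Appendix A.

### 1.1 Related Work

Constant ratios below $2$ are known for special cases. Examples are graph balancing (Ebenlendr, Krčál and Sgall 2014) and, in quasi-polynomial time, restricted assignment (Jansen and Rohwedder 2020, building on Svensson 2012). In general, even the configuration LP has integrality gap $2$ (Verschae and Wiese 2014). Schieber et al. (2026) achieve $\sqrt3$ when an oracle reveals which machines receive long jobs in an optimal schedule. Like them, we count a long job at a truncated size.

For goods, the egalitarian problem is known as Santa Claus. Chakrabarty, Chuzhoy and Khanna (2009) gave an $n^{\delta}$-approximation in polynomial time and a polylogarithmic one in quasi-polynomial time. We borrow the idea of indexing LP variables by chains of requests, with capacity constraints conditioned on each prefix. It appears in their work, in Bateni, Charikar and Guruswami (2009), and in Bamas, Morell and Rohwedder (2025).

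Our auction follows Bertsekas (1988) and uses the two-price bookkeeping of Garg and Kapoor (2006). Gairing, Monien and Woclaw (2007) gave a primal-dual $2$-approximation for $R\|C_{\max}$. We also use round-or-cut (Carr et al. 2000; An, Singh and Svensson 2017) and pessimistic estimators (Raghavan 1988).

The closest result is due to Bamas, Lindermayr, Megow, Rohwedder and Schlöter (2024). By a reduction to Santa Claus, they obtain $2-n^{-\delta}$ in polynomial time and $2-1/\mathrm{polylog}(n)$ in quasi-polynomial time, when the finite costs take only *two values*. For arbitrary costs their reduction goes only in the opposite direction, so it gives no scheduling algorithm.

## 2 Preliminaries

We use the ellipsoid method in the following standard form (Grötschel, Lovász and Schrijver 1993, Theorem 6.4.1).

**Fact 2.1.** *Let $K$ be the convex hull of a set of vectors in $\{0,1\}^d$. Suppose that a procedure, given a rational $x$, either accepts or returns a linear inequality valid for $K$ and violated by $x$. Suppose it runs in time polynomial in $d$, a parameter $Z$, and the encoding length of $x$. Then in time polynomial in $d$ and $Z$ one can find an accepted point or determine that $K=\emptyset$.*

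**Fact 2.2.** *Let $N\in\{\lfloor\nu\rfloor,\lceil\nu\rceil\}$ be random with mean $\nu\ge 0$. If $0\le u\le\eta\le1$, then $\mathbb E\,e^{uN}\le e^{(1+\eta)u\nu}$.*

Indeed, $N$ is a sum of independent Bernoulli variables, so $\mathbb E\,e^{uN}\le \exp(\nu(e^u-1))$, and $e^u-1\le u+u^2$.

## 3 Model and Definitions

From now on, agents are *machines*, chores are *jobs*, and allocations are *schedules*. The *makespan* of a schedule is the largest total cost on a machine, and $\mathrm{OPT}$ is its minimum. Jobs of cost zero on some machine are placed there and removed. By adding unusable machines, we may assume that $m$ exceeds a sufficiently large absolute constant.

**The Grid.** Let $\xi=m^{-2}$. The *grid* is the set of integer powers of $1+\xi$. Let $Y$ be the least grid point that is at least $m^3$, and let $L$ be the set of grid points in $[1,Y)$. The grid point after $t$ is $t+\xi t$. Hence, for every grid point $y\le Y$ and every real $q\in[0,y]$,

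$$
\sum_{t\in L,\ t<q}\xi t\ \ge\ q-1,
\qquad
\sum_{t\in L,\ q\le t<y}\xi t\ \le\ y-q. \tag{1}
$$

An instance is *normalized* if every pair $(i,j)$ is either forbidden or has a cost $p_{ij}\le1$ on the grid.

**Parameters.** Put
$$\Lambda=\lceil\ln Y\rceil,\qquad H=10\Lambda,\qquad \gamma=1/5000,\qquad \beta=\gamma/(2\Lambda).$$
Note that $\xi|L|\le1.01\Lambda$. The algorithm has two settings:

- *Full memory:* $\eta=1/100$ and $B=110$.
- *Memory $k$:* $\eta=1/H$ and $B=2000H\lceil m^{1/k}\rceil$.

In both settings, let
$$\lambda=\frac{4B\Lambda}{\gamma\eta},\qquad \varepsilon=\frac{\eta}{3\lambda}.$$
Then $\eta\le1/100$ and $10\xi\le\varepsilon\le\beta/300$. With full memory, $\varepsilon=\Theta(1/\log m)$. With memory $k$, $\varepsilon=\Theta(1/(m^{1/k}\log^4m))$.

We call a procedure *efficient* if it takes time $|I|^{O(\log m)}$ or $|I|^{O(k)}$, respectively, times a polynomial in the encoding length of its input.

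## 4 Main Loop

**The Program P1.** For a normalized instance, the variables are $x_{ij}\ge0$ for the allowed pairs, and the constraints are

$$
\sum_i x_{ij}=1\quad\forall j,\qquad
\sum_j p_{ij}x_{ij}\le1\quad\forall i,\qquad
\sum_{j:\,p_{ij}>1/2}x_{ij}\le1\quad\forall i. \tag{P1}
$$

We identify a schedule with its incidence vector. Every schedule of makespan at most $1$ satisfies P1.

> **(I) Round-or-Cut Oracle for P1**
>
> **Input:** A normalized instance and a solution $x$ of P1.
>
> **Output:** A schedule of makespan at most $2-\varepsilon$, or a linear inequality violated by $x$ and satisfied by all schedules of makespan at most $1$.

**Lemma 4.1.** *Given an efficient oracle (I), a schedule of makespan at most $(2-\varepsilon/2)\,\mathrm{OPT}$ can be computed efficiently.*

*Proof.* Let $T_0=\max_j\min_ip_{ij}$, so that $T_0\le\mathrm{OPT}\le nT_0$. Try the targets $T=T_0,(1+\xi)T_0,\dots$ in order. For each target, divide the costs by $T$, forbid those above $1$, and round the others down to the grid.

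Apply Fact 2.1 to the convex hull of the schedules of makespan at most $1$. A point outside P1 is cut off by a constraint of P1. Any other point is passed to (I), and is accepted if (I) returns a schedule.

A schedule is found, at the latest, for the first $T\ge\mathrm{OPT}$. Its true makespan is at most $(1+\xi)^2(2-\varepsilon)\,\mathrm{OPT}\le(2-\varepsilon/2)\,\mathrm{OPT}$. ∎

## 5 A Round-or-Cut Oracle for P1

Fix a solution $x$ of P1. All definitions in this section are relative to $x$.

### 5.1 Bins and Items

Let $v^-$ and $v^+$ be the least grid points that are at least $0.5$ and $0.6$, respectively. Then $v^+\le0.61$ and $v^+-v^-\ge1/12$.

Machine $i$ is *rich* if $\sum_{j:\,p_{ij}>v^+}x_{ij}\ge\beta$, and *poor* otherwise. Set $v_i=v^-$ for rich machines and $v_i=v^+$ for poor ones. Job $j$ is *large* on $i$ if $p_{ij}>v_i$, and *huge* on $i$ if $p_{ij}>0.8$.

An allowed pair $(i,j)$ is *restricted* if $i$ is poor and $j$ is huge on $i$. Let $E$ be the set of restricted pairs, and write $e=(i(e),j(e))$.

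Each machine $i$ has two *bins*: a volume bin $V_i$ and a slot $S_i$. The *items* are the jobs and one *dummy* per machine. Bin $b$ *admits* item $j$, with size $a_{bj}$, in the following cases.

- $V_i$ admits each allowed job that is not large on $i$, with size $p_{ij}$. It admits the dummy of $i$ with size $v_i$.
- $S_i$ admits each allowed job that is large on $i$, with size $1$, unless the pair is restricted. It admits the dummy of $i$ with size $1$.

Thus a large job takes the slot and pushes the dummy into the volume bin.

We turn $x$ into a fractional packing $\hat x$. Restricted pairs are omitted, and every other $x_{ij}$ goes to the bin of $i$ that admits $j$. The dummy of $i$ fills the rest of $S_i$, and its remaining fraction goes to $V_i$. The *load* of bin $b$ is $\sum_ja_{bj}\hat x_{bj}$.

**Observation 5.1.** *In $\hat x$, every bin has load at most $1$. If $i$ is rich, then $V_i$ has load at most $1-\beta/12$. If $i$ is poor, then at least half of its dummy is in $S_i$.*

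The first two claims hold because a large job adds at most $v_ix_{ij}$ to $V_i$, in place of $p_{ij}x_{ij}$. The third holds because the large jobs on a poor machine have mass below $\beta$.

### 5.2 States

A *history* is a sequence $(e_1,\theta_1),\dots,(e_d,\theta_d)$ in $E\times L$, with $1\le d\le H$. It describes a chain of permits, each requested by the preceding one. We call $\theta_g$ the *level* of entry $g$.

The *state* of a history is a sublist of the triples $(e_g,\theta_g,g)$.

- With full memory, all triples are kept.
- With memory $k$, split $[1,Y)$ into $3k$ consecutive intervals, called *bands*, each of ratio $Y^{1/(3k)}\le2m^{1/k}$. A triple is kept if its level lies in a strictly higher band than all later levels. At most $3k$ triples are kept.

There are $|I|^{O(\log m)}$ or $|I|^{O(k)}$ states, respectively.

The last triple is always kept. It gives the state $s$ its pair $e(s)=(i(s),j(s))$, its level $\theta_s$ and its depth $d(s)$. When $(e,\theta)$ is appended to a history with state $s$, the new state depends only on $s$ and $(e,\theta)$. We denote it by $s\oplus(e,\theta)$. We write $s\preceq s'$ if $s$ is a prefix of $s'$, possibly $s'$ itself.

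**Observation 5.2.** *If the state of a history has prefix $s$, then the first $d(s)$ entries of the history have state $s$.*

With memory $k$, this holds because entry $d(s)$ is in a higher band than all later entries. Those entries therefore do not affect which earlier ones are kept.

### 5.3 The Program P2

The program has a parameter $\chi\in\mathbb R^E$, and all its variables are non-negative. Each state $s$ has a *multiplicity* $\mu_s$ and its own *flow*. The flow puts an amount $f_s(b,t)$ on each *node* $(b,t)$, where $b$ is a bin and $t\in L$ is a level.

Let $\Omega$ be the set of grid points in $[1.5,1.6]$, and define $\alpha$ by $\alpha\sum_{\omega\in\Omega}\omega=1+\eta$. The flow of $s$ obeys four linear rules.

1. **Source.** For each $\omega\in\Omega$, an amount $\alpha\mu_s$ is delivered to $(V_{i(s)},\omega\theta_s)$.
2. **Displacement.** Each node $(b,t)$ displaces an amount $\hat x_{bj}f_s(b,t)$ of each item $j$ that $b$ admits, at level $a_{bj}t$.
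3. **Relocation.** The total amount of $j$ displaced at a level $q$ is split into variables. There is one *move* for each bin $b'$ admitting $j$, and one *request* for each $e\in E$ with $j(e)=j$. A move of amount $z$ delivers $a_{b'j}z$ to $(b',q/a_{b'j})$. A request of amount $z$ delivers $z$, at level $q$, to the state $s\oplus(e,q)$.
4. **Conservation.** For $t\in L$, the amount $f_s(b,t)$ equals the total delivered to $(b,t)$.

The *value* of an amount is the amount times its level. Deliveries at levels $Y$ and above are ignored. Deliveries at levels below $1$ are *lost*, as are all requests when $d(s)=H$. Let $\ell_s$ be the total lost value, and let $\mu_{s,s'}$ be the amount delivered to state $s'$.

A *resource* $r$ is a node or a poor machine. Its usage by $s$ and its capacity are

$$
\begin{aligned}
U_s(b,t)&=f_s(b,t)/\xi, & \mathrm{cap}(b,t)&=h_b,\\
U_s(i)&=\mu_s\cdot\mathbf 1[i(s)=i], & \mathrm{cap}(i)&=2\Lambda\textstyle\sum_{e:\,i(e)=i}\chi_e .
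\end{aligned}
$$

The remaining variables are $h_b$ for bins, $z_{bj}$ whenever $b$ admits $j$, and $\rho_e$ for $e\in E$. Besides the flow rules, the constraints are:

$$
\begin{aligned}
&\text{(P2.1)} && \mu_s=\xi\,(\rho_{e(s)}+\chi_{e(s)}/10) && \text{if } d(s)=1,\\
& && \mu_s=\textstyle\sum_{s'}\mu_{s',s} && \text{if } d(s)>1,\\
&\text{(P2.2)} && \textstyle\sum_s(1+\eta)^{d(s)}\,U_s(r)\le\mathrm{cap}(r) && \forall r,\\
&\text{(P2.3)} && \textstyle\sum_{s'\succeq s}(1+\eta)^{d(s')-d(s)}\,U_{s'}(r)\le110\,\mu_s && \forall s,r,\\
&\text{(P2.4)} && \textstyle\sum_s\ell_s\le7m^2\Lambda,\\
&\text{(P2.5)} && \textstyle\sum_b(h_b\hat x_{bj}+z_{bj})+\sum_{e:\,j(e)=j}\rho_e\ge1 && \forall\text{ items } j,\\
&\text{(P2.6)} && h_b+\textstyle\sum_ja_{bj}z_{bj}\le1 && \forall b,\\
&\text{(P2.7)} && \rho_e\le\chi_e && \forall e\in E.
\end{aligned}
$$

Constraints (P2.5) and (P2.6) reserve a fraction $h_b$ of each bin, with its contents in $\hat x$, for the flows. Everything else is repacked by $z$ or sent to restricted pairs by $\rho$. Constraint (P2.2) fits the flows into the reserved parts, and (P2.3) limits the effect of a single permit.

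**Lemma 5.3.** *For every schedule $\sigma$ of makespan at most $1$, P2 is feasible with $\chi=\sigma|_E$.*

The proof is in Appendix A. The lemma reduces (I) to the following task.

> **(II) Rounding Procedure for P2**
>
> **Input:** A solution $x$ of P1, and a solution of P2 with $\chi=x|_E$.
>
> **Output:** A schedule of makespan at most $2-\varepsilon$.

**Lemma 5.4.** *Given an efficient procedure (II), an efficient oracle (I) can be constructed.*

*Proof.* Solve P2 with $\chi=x|_E$. If it is feasible, call (II). Otherwise, note that for fixed $x$ the parameter $\chi$ occurs only in the right-hand sides, and linearly. A Farkas certificate therefore gives a linear inequality that is violated by $x|_E$ and holds for every $\chi$ making P2 feasible. By Lemma 5.3, it is a valid answer. ∎

## 6 A Rounding Procedure for P2

Fix an input of (II). Since $\chi=x|_E$, every poor machine has $\mathrm{cap}(i)\le2\Lambda\beta=\gamma$. Define the per-unit quantities

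$$
w(s,s')=\mu_{s,s'}/\mu_s,\qquad \bar U_s=U_s/\mu_s,\qquad \bar\ell_s=\ell_s/\mu_s .
$$

If $\mu_s=0$, the flow of $s$ vanishes by (P2.3), and we set these quantities to $0$.

> **(III) Permit Issuer for P2**
>
> **Input:** Distinct states, queried one at a time in an adaptively chosen order.
>
> **Output:** For each queried state $s$, an integer $N_s\ge0$, with $N_s=0$ if $\mu_s=0$. At all times, the set $Q$ of queried states satisfies:
>
> **(a)** $\displaystyle\sum_{s\in Q}N_s\bar U_s(r)\le\lambda(\mathrm{cap}(r)+\gamma)$ for every resource $r$;
>
> **(b)** $\displaystyle\lambda\!\!\sum_{s\in Q,\,d(s)=1}\!\!\mu_s\theta_s+\sum_{s\in Q}N_s\Big(\bar\ell_s+\sum_{s'\in Q}w(s,s')\theta_{s'}\Big)\le\sum_{s\in Q}N_s\theta_s+8\lambda m^2\Lambda .$

Condition (a) says that the issued permits overuse no resource. Condition (b) says that their total value keeps up with the value requested.

**Lemma 6.1.** *Given an efficient issuer (III), an efficient procedure (II) can be constructed.*

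The rest of this section proves the lemma.

### 6.1 The Auction

The auction places whole items in bins. It keeps a price $y_b$ for each bin and a last bid $\pi_j$ for each item. We write $y(V_i)$ and $y(S_i)$ for the two prices of machine $i$.

An item is *stale* if the price of its bin has risen since it entered. A queried state $s$ is a *permit* of job $j(s)$ as long as $N_s\ge1$ and $\theta_s\ge y(S_{i(s)})$. It lets the job enter $S_{i(s)}$, with size $1$.

Machine $i$ is *tight* if $S_i$ holds a huge job and $V_i$ holds the dummy. A slot is *overfull* if it holds two items. The bin $V_i$ is *overfull* if its load exceeds $1+v_i$, or if $i$ is tight and the load exceeds $1+v_i-\varepsilon$.

> **Algorithm 1: The Auction**
>
> Start with all $y_b=1$, all $\pi_j=0$, and all items unplaced. Repeatedly perform the first step that applies.
>
> 1. **Some bin $b$ is overfull.** If $b$ has no stale item, then *fail* if $y_b=Y$, and otherwise multiply $y_b$ by $1+\xi$. Then evict one stale item from $b$.
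> 2. **Some item $j$ is unplaced.** Let $c$ be the minimum of $Y$ and of $a_{bj}y_b$ over the bins admitting $j$. While $j$ has no permit and some unqueried state $s$ has $j(s)=j$ and $\theta_s<c$, query such a state of lowest level. Then:
>    - If $j$ has a permit $s$, set $\pi_j=\theta_s$ and put $j$ in $S_{i(s)}$.
>    - Otherwise, set $\pi_j=c$. If $c=Y$, *fail*. If $c<Y$, put $j$ in a bin attaining $c$.
> 3. **Otherwise,** return the schedule given by the placement.

There are at most $2m|L|$ price increases, and each makes at most $n+m$ items stale. So the number of evictions and bids is polynomial, and the auction is efficient.

A returned schedule has makespan at most $2-\varepsilon$. If $S_i$ holds no job, machine $i$ has cost at most $1+v_i\le1.61$. If $S_i$ holds a job, the dummy is in $V_i$. The cost is then at most $1+(1-\varepsilon)$ if that job is huge, and at most $0.8+1$ otherwise.

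It remains to show that the auction never fails. The following invariants hold because prices never fall and rise only in bins without stale items, and because a job queries states only when it has no permit.

**Observation 6.2.**

1. *Always $\pi_j\le Y$, and $\pi_j\le a_{bj}y_b$ for every bin $b$ admitting $j$.*
2. *An item in bin $b$ entered at a price of at least $y_b/(1+\xi)$. Its bid is at least its size times that price.*
3. *Every state $s$ with $\theta_s<\pi_{j(s)}$ has been queried.*
4. *A job $j$ has at most one permit. If it has a permit $s$, then $\pi_j=\theta_s$, and $j$ is in $S_{i(s)}$ or unplaced.*

### 6.2 The Auction Does Not Fail

Suppose that it fails, and consider the values at that moment. Let $Q^+=\{s\in Q:N_s\ge1\}$, and let $g_s=\max\{0,\theta_s-y(S_{i(s)})\}$. Define

$$
D=\sum_by_b-\sum_j\pi_j,\qquad
\delta_b=y_b-\sum_j\hat x_{bj}\pi_j,\qquad
\Delta=\sum_b\delta_b,
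$$

$$
W=\sum_{s\in Q}N_s\theta_s,\qquad
\Gamma=\sum_{s\in Q^+}g_s,\qquad
R=\sum_{e\in E}\rho_e\pi_{j(e)},\qquad
M=\sum_{e\in E}x_e\pi_{j(e)}.
$$

Sums over $j$ include the dummies. We can write

$$
\delta_b=\Big(1-\sum_ja_{bj}\hat x_{bj}\Big)y_b+\sum_j\hat x_{bj}\,(a_{bj}y_b-\pi_j), \tag{2}
$$

and every term here is non-negative. Moreover,

$$
\Delta=D+M
\qquad\text{and}\qquad
\sum_bh_b\delta_b\le D+R. \tag{3}
$$

The equality holds because $\hat x$ omits exactly the restricted pairs. For the inequality, multiply (P2.5) by $\pi_j$ and sum over the items. Observation 6.2(1) and (P2.6) then give
$$\sum_j\pi_j\le\sum_bh_b(y_b-\delta_b)+\sum_b(1-h_b)y_b+R.$$

Failure gives an upper bound on $D$.

**Lemma 6.3.** $D\le-Y/3-\Gamma+2\varepsilon W+12\varepsilon\Delta/\beta+6m^2$.

*Proof.* Let $\mathrm{load}_b$ be the load of $b$ in the auction. By Observation 6.2(2) and (4),

$$
D\le\sum_by_b\big(1-(1-\xi)\,\mathrm{load}_b\big)-\Gamma .
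$$

If the auction fails in Step 2, we may subtract a further $Y$, the bid of the failing item. If it fails in Step 1, the failing bin has price $Y$ and load at least $1.4$, so its term is at most $-Y/3$.

A bin of price $1$ contributes at most $1$. Every other bin has had an eviction at its current price, and its load has not decreased since its last eviction. Items in $V_i$ have size at most $v_i$. So such a bin has load at least $1$, unless it is the volume bin of a machine that was tight just before that eviction. Call these exceptional bins *deficient*. Their load is at least $1-\varepsilon$. Therefore

$$
D\le-Y/3-\Gamma+2m+2m\xi Y+\varepsilon\sum_{V_i\text{ deficient}}y(V_i),
$$

where $2m+2m\xi Y\le6m^2$.

If $i$ is rich, then $y(V_i)\le12\delta_{V_i}/\beta$ by (2) and Observation 5.1.

Now let $i$ be poor with $V_i$ deficient, and consider the moment of the last eviction from $V_i$. The dummy had chosen $V_i$ over $S_i$, at a price of at least $y(V_i)/(1+\xi)$. So the slot price at that moment was at least $v_i\,y(V_i)/(1+\xi)$. The huge job in the slot had entered with a permit $s\in Q^+$. By Observation 6.2(2),
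$$\theta_s\ge v_i\,y(V_i)/(1+\xi)^2\ge y(V_i)/2.$$
Different machines give different states $s$. Hence the prices of the deficient bins of poor machines sum to at most $2W$. ∎

Next we charge each issued permit to its flow. For a node $(b,t)$, put

$$
\delta_b(t)=\xi t\cdot\mathbf 1[t<y_b]\cdot\Big(1-\sum_{j:\,\pi_j>a_{bj}t}a_{bj}\hat x_{bj}\Big).
$$

The last factor is the empty volume of $b$ in $\hat x$ plus the volume of the items with $\pi_j/a_{bj}\le t$. Applying (1) to each of these terms and comparing with (2) gives

$$
\sum_{t\in L}\delta_b(t)\le\delta_b. \tag{4}
$$

**Lemma 6.4.** *For every $s\in Q^+$, with $i=i(s)$,*

$$
(1+\eta)\theta_s\le\sum_{b,t}\bar U_s(b,t)\,\delta_b(t)+\bar\ell_s+\sum_{s'\in Q}w(s,s')\theta_{s'}+100(\delta_{S_i}+g_s).
$$

*Proof.* Suppose first that $y(V_i)\le1.6\,\theta_s$. The bid of the dummy is at most $v_i\,y(V_i)$, and $\hat x$ has at least half of the dummy in $S_i$. By (2), $y(S_i)\le v_i\,y(V_i)+2\delta_{S_i}$. Hence
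$$\theta_s\le y(S_i)+g_s\le0.976\,\theta_s+2\delta_{S_i}+g_s,$$
which gives $(1+\eta)\theta_s\le100(\delta_{S_i}+g_s)$.

Now suppose that $y(V_i)>1.6\,\theta_s$. Consider the flow of $s$ divided by $\mu_s$, and let $C$ be the set of nodes $(b,t)$ with $t<y_b$. The source delivers value $(1+\eta)\theta_s$, all of it into $C$.

A node $(b,t)$ passes a fraction $a_{bj}\hat x_{bj}$ of its value to item $j$, and relocation preserves value. Call a displacement of $j$ at level $q$ *low* if $q<\pi_j$. The value in $C$ that is not passed to low displacements is exactly $\sum_{b,t}\bar U_s(b,t)\delta_b(t)$.

Consider what happens to a low displacement. A move to $b'$ has level $q/a_{b'j}<y_{b'}$ by Observation 6.2(1), so it returns to $C$ or is lost. A request is lost or, by Observation 6.2(3), reaches a state in $Q$. Summing conservation of value over $C$ and cancelling the returning moves proves the claim. ∎

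*Proof of Lemma 6.1.* Multiply the inequality of Lemma 6.4 by $N_s$ and sum over $Q^+$. The left side becomes $(1+\eta)W$. We bound the right side in three parts.

- By (a) and (4), the first terms total at most $\lambda\sum_b(h_b+\gamma)\delta_b$.
- By (a), the numbers $N_s$ on one poor machine total at most $2\gamma\lambda$. So the last terms total at most $200\gamma\lambda(\Delta+\Gamma)$.
- We have $\sum_e(\rho_e+x_e/10)\le1.1\beta m\le m$. With (P2.1), Observation 6.2(3) and (1), this gives $\sum_{s\in Q,\,d(s)=1}\mu_s\theta_s\ge R+M/10-m$. By (b), the two middle terms total at most $W-\lambda(R+M/10)+9\lambda m^2\Lambda$.

Dividing by $\lambda$ and using $201\gamma\le1/20$, we get

$$
\frac{\eta W}{\lambda}+R+\frac M{10}\le\sum_bh_b\delta_b+\frac{\Delta+\Gamma}{20}+9m^2\Lambda .
$$

By (3), this implies

$$
\frac{\eta W}{\lambda}+\frac\Delta{20}\le1.1\,D+\frac\Gamma{20}+9m^2\Lambda .
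$$

Now substitute Lemma 6.3. Since $2.2\,\varepsilon\le\eta/\lambda$ and $13.2\,\varepsilon/\beta\le1/20$, the terms in $W$, $\Delta$ and $\Gamma$ can all be dropped. What remains implies $Y/3\le9m^2\Lambda+7m^2$. This contradicts $Y\ge m^3$, so the auction never fails. ∎

## 7 A Permit Issuer for P2

A *path* is a sequence of states $s_0,\dots,s_q$ of consecutive depths, with $q\ge0$. Its *weight* is $\prod_{g<q}w(s_g,s_{g+1})$. We first bound the total effect of one permit.

**Lemma 7.1.** *For every state $s_0$ and resource $r$,*

$$
\sum_{\text{paths }s_0,\dots,s_q}(1+\eta)^q\cdot\text{weight}\cdot\bar U_{s_q}(r)\le B .
$$

*Proof.* We may assume that $\mu_{s_0}>0$ and consider only paths of positive weight. Call a path *nested* if its first state is a prefix of all its states. By (P2.1), the paths from $s_0$ to $s'$ have total weight at most $\mu_{s'}/\mu_{s_0}$. So by (P2.3), the nested paths from any one state contribute at most $110$. With full memory, every path is nested.

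With memory $k$, split each path at the last state $s_g$ whose level is in the highest band visited by the path. The part starting at $s_g$ is nested, and $\theta_{s_g}\ge\theta_{s_0}/(2m^{1/k})$.

A flow creates value only at its source, so $\sum_{s'}w(s,s')\theta_{s'}\le(1+\eta)\theta_s$ for every $s$. Hence, for each $g$, the possible initial parts $s_0,\dots,s_g$ have total weight at most $2m^{1/k}(1+\eta)^g$. As $\eta=1/H$, the whole sum is at most
$$\sum_{g<H}220\,m^{1/k}(1+\eta)^{2g}\le220e^2Hm^{1/k}\le B. \qquad ∎$$

**Lemma 7.2.** *There is an efficient deterministic issuer (III).*

*Proof.* We maintain numbers $\nu_s$, $N_s$ and $\tilde N_s$ for *all* states, defined in order of depth. Let $n_s=\lambda\mu_s$ if $d(s)=1$, and $n_s=0$ otherwise. Put

$$
\nu_s=n_s+\sum_{s'}N_{s'}\,w(s',s).
$$

For $s\in Q$, the number $N_s$ is the answer given, and $\tilde N_s=N_s$. For $s\notin Q$, put

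$$
N_s=\nu_s,\qquad \tilde N_s=(1+\eta)\Big(n_s+\sum_{s'}\tilde N_{s'}\,w(s',s)\Big).
$$

By induction, $\tilde N_s\ge N_s$ for all $s$, and $\tilde N_s\ge(1+\eta)\nu_s$ for $s\notin Q$.

Let $\Psi_r=\sum_s\tilde N_s\bar U_s(r)$. The potential is $\Phi=\Phi_1+\Phi_2$, where

$$
\Phi_1=\frac1\lambda\sum_s\big(\theta_s(\nu_s-N_s)+N_s\bar\ell_s\big),
\qquad
\Phi_2=2mY\sum_r\exp\Big(\frac\eta B\big(\Psi_r-\lambda(\mathrm{cap}(r)+\gamma)\big)\Big).
$$

**Initial value.** When $Q=\emptyset$, we have $N_s=\lambda\mu_s$ and $\tilde N_s=(1+\eta)^{d(s)}\lambda\mu_s$. So $\Phi_1\le7m^2\Lambda$ by (P2.4), and $\Psi_r\le\lambda\,\mathrm{cap}(r)$ by (P2.2). There are at most $m^4$ resources, and each exponential is at most $e^{-4\Lambda}\le m^{-12}$. Thus $\Phi_2\le1$.

**Answering a query.** Suppose that $s$ is answered by a random $N\in\{\lfloor\nu_s\rfloor,\lceil\nu_s\rceil\}$ with mean $\nu_s$. The new $\Phi_1$ is an affine function of $N$ that takes the old value at $N=\nu_s$. So its expectation is unchanged.

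Each $\Psi_r$ changes by $(N-\tilde N_s)F$, where $\tilde N_s$ is the old value and $0\le F\le B$ by Lemma 7.1. Apply Fact 2.2 with $u=\eta F/B$. Since $\tilde N_s\ge(1+\eta)\nu_s$, the expectation of $\Phi_2$ does not increase.

So one of the two possible answers does not increase $\Phi$. The issuer evaluates both and gives the better one. Polynomially many bits of precision keep the accumulated error below $1$. Thus $\Phi\le8m^2\Lambda$ at all times. If $\mu_s=0$, then $\nu_s=0$ and the answer is $0$.

**Condition (b).** We have $\Phi_1\le8m^2\Lambda$, and $\nu_s=N_s$ outside $Q$. Expand $\nu_s$ for $s\in Q$, and drop the non-negative terms that come from unqueried states. This gives (b).

**Condition (a).** Let $X=\max_r(\Psi_r/\lambda-\mathrm{cap}(r)-\gamma)$, and suppose that $X\ge0$. Summing over the poor machines gives
$$\sum_sN_s\le\sum_i\Psi_i\le\lambda m(1+X),$$
so $\Phi_1\ge-mY(1+X)$. Since $\eta\lambda/B\ge1$, we also have $\Phi_2\ge2mY(1+X)$. Then $\Phi\ge mY>8m^2\Lambda$, a contradiction. Hence $X<0$, which implies (a). ∎

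## 8 The Main Result

**Theorem 8.1.** *There is an absolute constant $c>0$ such that makespan minimization on $m\ge2$ unrelated machines has deterministic algorithms with:*

1. *ratio $2-c/(m^{1/k}\log^4m)$ and running time $|I|^{O(k)}$, for every integer $k\ge1$;*
2. *ratio $2-c/\log m$ and running time $|I|^{O(\log m)}$.*

*Proof.* Lemma 7.2 supplies the issuer (III). Lemma 6.1 turns it into the rounding procedure (II), and Lemma 5.4 turns that into the oracle (I). Lemma 4.1 then gives the ratio $2-\varepsilon/2$. Memory $k$ yields the first statement, and full memory yields the second. ∎

Taking $k>1/\delta$ gives the following.

**Corollary 8.2.** *For every fixed $\delta>0$, there is a deterministic polynomial-time $(2-\Omega(m^{-\delta}))$-approximation for $R\|C_{\max}$.*

## 9 Applications

In this section, $\varepsilon$ and "efficient" refer to either setting of Section 3.

### 9.1 Individual Cost Limits

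Suppose that agent $i$ has a limit $T_i>0$. Dividing her costs by $T_i$ gives another instance of the same problem.

**Corollary 9.1.** *One can efficiently find an allocation in which every agent $i$ has cost at most $(2-\varepsilon/2)T_i$, or else determine that no allocation meets all the limits.*

### 9.2 Deterministic Leximin for Chores

The approximation notion of Hartman et al. (2025) has a direct analogue for costs. Sort cost vectors in non-increasing order. Call an allocation an *$A$-leximin-approximation* if its vector is lexicographically at most $A$ times the vector of every allocation.

**Corollary 9.2.** *A $(2-\varepsilon/3)$-leximin-approximate allocation of additive chores can be computed efficiently.*

*Proof.* The case $\mathrm{OPT}=0$ is trivial. Otherwise, the largest cost in our allocation is strictly below $(2-\varepsilon/3)\,\mathrm{OPT}$, so the first coordinate decides every comparison. ∎

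As the proof shows, this notion gives no separate guarantee for the later coordinates.

## 10 Conclusion and Future Work

An ascending auction, with permits rationed by a linear program, improves the ratio $2-1/m$ for arbitrary additive costs. The margin below $2$ grows to $\Omega(m^{-\delta})$ in polynomial time and to $\Omega(1/\log m)$ in quasi-polynomial time.

**A Constant Margin.** With full memory, the logarithmic loss comes from enforcing condition (a) on every resource, and from counting a machine's permits over all levels. Section 6 uses only price-weighted sums of these conditions. Could an issuer that controls only those sums give a constant ratio below $2$ in quasi-polynomial time?

**Best of Both Worlds.** Is there an efficiently computable lottery that is nearly leximin in expectation and whose every outcome meets the bound of Theorem 8.1?

## Appendix A: P2 Is a Relaxation (Proof of Lemma 5.3)

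Let $E_\sigma$ be the set of restricted pairs used by $\sigma$. Each machine has at most one such pair. Pack $\sigma$ by the rule of Section 5.1, keeping the bins and sizes defined by $x$. The jobs of $E_\sigma$ are omitted, and every other item $j$ lies in a single bin $b(j)$. All loads are at most $1$. For $e\in E_\sigma$, the load of $V_{i(e)}$ is at most $0.2$.

Below, $e$ and $e'$ range over $E_\sigma$. All other restricted pairs get $\rho=0$ and receive no requests.

**The Variables $h$, $z$ and $\rho$.** Define a matrix indexed by bins, and a vector for each $e$:

$$
A(b,b')=\sum_{j:\,b(j)=b}a_{bj}\hat x_{b'j},
\qquad
h^e=0.8\sum_{q\ge0}A^q\,\mathbf 1_{V_{i(e)}} .
$$

Let $h=\sum_eh^e$. This is the least non-negative solution of
$$h=0.8\sum_e\mathbf 1_{V_{i(e)}}+Ah.$$
Row $b$ of $A$ sums to at most the load of $b$ in the packing of $\sigma$. So the right side maps the all-ones vector to a vector that is at most $1$. Iterating from $0$ shows that the series converge and that $h\le1$.

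For an item $j$, put $h^e(j)=\sum_b\hat x_{bj}h^e_b$ and $h(j)=\sum_eh^e(j)\le1$. Set
$$z_{b(j),j}=1-h(j),\qquad \rho_e=1-h(j(e)),$$
and set all other $z_{bj}$ to $0$. Constraints (P2.5) and (P2.7) are immediate. The left side of (P2.6) is the load of $b$ in the packing of $\sigma$, plus $0.8$ if $b=V_{i(e)}$ for some $e$. It is therefore at most $1$.

**The Flows.** Every displaced item follows $\sigma$: it moves to $b(j)$, or it requests its pair in $E_\sigma$. We take the least flow obeying these rules, obtained by summing over all finite sequences of moves.

For the moment, let the flow continue at all grid levels, including those outside $L$. This can only increase the amounts. One round of moves acts on the total amounts in the bins as the matrix $A$. So a unit amount delivered to $V_{i(e)}$ puts a total of $h^e_b/0.8$ on bin $b$, and requests a total of $h^e(j(e'))/0.8$ of the pair $e'$. Scaling the initial level scales all later levels by the same factor.

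Now sum over the $|\Omega|$ source levels. We obtain functions $F^e$, independent of $\theta$, with the following meaning. A unit of multiplicity at $(e,\theta)$ delivers at most $F^e(b,t/\theta)$ to $(b,t)$, and requests at most $F^e(e',\theta'/\theta)$ of $(e',\theta')$. They satisfy

$$
\sum_\tau F^e(b,\tau)=\kappa h^e_b,\qquad
\sum_\tau F^e(e',\tau)=\kappa h^e(j(e')),\qquad
F^e(b,\tau)\le\frac{\alpha h^e_b}{0.8}\le15\,\xi h^e_b, \tag{5}
$$

where $\kappa=\alpha|\Omega|/0.8\le0.842$. The numerical bounds use $\alpha|\Omega|\le1.01/1.5$ and $|\Omega|\ge0.06/\xi$.

We first assign multiplicities to histories. Those of length $1$ follow (P2.1). Each history runs the flow above, scaled by its multiplicity, and its requests are the multiplicities of its extensions. The variables of a state are then the sums over all histories with that state. By linearity, the flow rules and (P2.1) hold.

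**Constraint (P2.2).** Let $m_d(e,\theta)$ be the total multiplicity of the histories of length $d$ that end in $(e,\theta)$. We claim that

$$
\sum_d(1+\eta)^d\,m_d(e,\theta)\le1.15\,\xi. \tag{6}
$$

Use induction on the number of terms, for all $(e,\theta)$ at once. By (5) and the induction hypothesis, the sum for $(e',\theta')$ is at most

$$
(1+\eta)\Big[\xi\big(1.1-h(j(e'))\big)+1.15\,\xi\,\kappa\,h(j(e'))\Big].
$$

Since $1.15\,\kappa\le1$, this is at most $1.01\cdot1.1\,\xi\le1.15\,\xi$.

By (5) and (6), the left side of (P2.2) for a node $(b,t)$ is at most $1.15\,\kappa h_b\le h_b$. For a poor machine with a pair in $E_\sigma$, it is at most $1.15\,\xi|L|\le2\Lambda$. For any other poor machine it is $0$.

**Constraint (P2.3).** Start from one unit of multiplicity at some history. For each $e'$, its extensions by $q$ entries that end in the pair $e'$ have total multiplicity at most $\kappa^q$. This follows by induction from (5) and $\sum_eh^e(j(e'))\le1$.

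These extensions therefore use at most $\kappa^q$ of any machine. By the last part of (5), they use at most $15\kappa^q$ of any node. Finally,
$$15\sum_{q\ge0}\big((1+\eta)\kappa\big)^q\le110.$$
By Observation 5.2, every history whose state has prefix $s$ equals or extends a history with state $s$. Summing over the histories with state $s$ gives (P2.3).

**Constraint (P2.4).** By (6), the total multiplicity is at most $2m\Lambda$. By (5), each unit of multiplicity delivers a total amount of at most $3m$ to the $2m$ bins and the at most $m$ pairs. So the value lost at levels below $1$ is at most $6m^2\Lambda$.

By (5) and induction, $m_H(e,\theta)\le1.1\,\xi\kappa^{H-1}$. Since $H\ge30\ln m$, we have $\kappa^H\le m^{-5}$. The value lost at depth $H$ is at most the source value at that depth, which is at most
$$m|L|\cdot1.1\,\xi\kappa^{H-1}\cdot1.01\,Y\le1.$$
The total loss is thus at most $7m^2\Lambda$. ∎
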